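# The geometric P=W conjecture for compact Riemann surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the geometric P=W conjecture of Katzarkov, Noll, Pandit and Simpson for compact Riemann surfaces of genus at least two, for every connected reductive group, topological type and central twist. We also show that these character varieties have dlt log Calabi–Yau compactifications whose dual complexes are PL spheres. The starting point is the description of the symplectic volume form as a Reidemeister torsion, which we evaluate by cutting the surface along one curve.

## 1. Introduction

Let $\Sigma$ be a compact Riemann surface of genus $g\ge2$, with fundamental group $\pi$. Let $G\neq1$ be a connected complex reductive group, and let $\zeta$ be a central element of $[G,G]$. Put
$$R_\zeta(G)=\Big\{(a_1,b_1,\dots,a_g,b_g)\in G^{2g}:\ \prod[a_i,b_i]=\zeta\Big\}.$$
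Throughout, $X$ is a connected component of $R_\zeta(G)/\!\!/G$ and $d=\dim X$. For $\zeta=1$ we get the ordinary character varieties. For $GL_n$ or $SL_n$ and a primitive $n$-th root of unity we get the smooth varieties of the cohomological P=W conjecture.

There are two natural maps defined near infinity in $X$.

* Nonabelian Hodge theory [Co, Si1] turns the Hitchin map into a proper continuous map $\chi:X\to\mathcal A\cong\mathbb R^d$. Scaling the Higgs field defines an action of $\mathbb R_{>0}$ on the Hitchin base $\mathcal A$. Outside a compact set we obtain a map $\bar\chi$ to the sphere $S(\mathcal A)=(\mathcal A\setminus0)/\mathbb R_{>0}$.
* A *dlt compactification* is a projective dlt pair $(\bar X,D)$ with $D$ reduced and $\bar X\setminus D=X$. A partition of unity near $D$ gives a map $\mathrm{ev}$ to the dual complex $\mathcal D(D)$; see §5.

**Theorem A.** *The variety $X$ has a dlt compactification with $K_{\bar X}+D\sim0$. For every dlt compactification with $K_{\bar X}+D\sim_{\mathbb Q}0$, the complex $\mathcal D(D)$ is PL homeomorphic to $S^{d-1}$.*

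**Theorem B.** *For every dlt compactification of $X$ there is a homotopy equivalence $\phi:\mathcal D(D)\to S(\mathcal A)$ such that $\phi\circ\mathrm{ev}\simeq\bar\chi$ outside a compact subset of $X$.*

Theorem B is the geometric P=W conjecture [KNPS, Conj. 1.1], in the form given by Mauri, Mazzon and Stevenson [MMS, Conj. 4.2.7]. Theorem A proves [MMS, Conj. 1.3.1] for $g\geq 2$. We do not treat punctured surfaces.

### Previous results

Mauri, Mazzon and Stevenson proved the geometric P=W conjecture in rank one, and for $GL_n$ and $SL_n$ in genus one. In genus $g\ge2$, the best results known to us concern rank two. Argüz and Bousseau [ArB] constructed dlt log Calabi–Yau compactifications for $SL_2$, building on work of Ayilliath-Kutteri, Farajzadeh-Tehrani and Frohman. Huang and Su [HS] proved Theorem B for $SL_2$ and $GL_2$ with $\zeta=1$.

For punctured surfaces, the dual complex is known to be a homotopy sphere under genericity hypotheses on the monodromy, by Simpson [Si2] and Su [Su1]. Su [Su2] constructed log canonical log Calabi–Yau compactifications for reductive groups and generic monodromy. These hypotheses exclude the ordinary character varieties of closed surfaces.

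### Method

We use the idea of Heusener and Porti [HP], which extends a formula of Witten [Wi]. The symplectic volume form is a Reidemeister torsion, hence a quotient of Haar forms. When the surface is cut, the cutting circle contributes its own torsion, a Weyl determinant.

In §3 we cut along a nonseparating curve. The Weyl determinant cancels, and the volume form becomes the invariant form of an algebraic torus, birational to a Weyl group cover of $X$. The torus is built in the manner of Fock and Goncharov [FG]. In §4 we linearize the Weyl group action on its tropicalization, and in §5 we deduce Theorem A.

In §6 we show that growth rates of regular functions determine the limiting spectral curve. In rank two this is due to Daskalopoulos, Dostoglou and Wentworth [DDW]. The approximation argument of §7, and the use of a Hitchin section in §8, follow the scheme of [HS]. We treat the components without a Hitchin section by comparing periods of the volume form.

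## 2. Preliminaries

### Character varieties

Consider the isogenies
$$\hat G=Z\times G_{sc}\longrightarrow G\longrightarrow G'=G_{ad}\times G/[G,G],$$
where $Z$ is a torus and $G_{sc}$ is semisimple and simply connected. Let $\Gamma$ be the kernel of the first one. The variety $X$ maps finitely onto a component $X'$ of the ordinary $G'$-character variety, and $\chi$ is pulled back from $X'$.

Fix an embedding $G'\subset SL_N$ and use its trace form on $\mathfrak g$. Let $\omega$ be Goldman's form [Go], and put $\Omega=\omega^{d/2}/(d/2)!$. We use the following known facts.

**(F1)** The variety $R_\zeta(G_{sc})$ is irreducible and normal. Its general point is irreducible, and its image in $G_{ad}$ has trivial centralizer [Li, HSS, Sh].

Consequently $X=\hat X/\Gamma^{2g}$, where $\hat X=Z^{2g}\times(R_{\hat\zeta}(G_{sc})/\!\!/G_{sc})$ for some $\hat\zeta$, and $\Gamma^{2g}$ acts faithfully. Likewise, the degree of $X\to X'$ depends only on $G$ and $g$.

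**(F2)** The pair $(X,\omega)$ has symplectic singularities [HSS, Sh]. In particular, $X$ has canonical singularities and $\Omega$ generates $K_X$. (The twisted case follows from the untwisted one because $X\to X'$ is étale in codimension one.)

**(F3)** Every element of a connected complex semisimple group is a commutator [Re].

**(F4)** A morphism between algebraic tori is a translate of a homomorphism. Hence a connected algebraic group can act on a torus only by translations.

### Skeleta

A nonzero rational top form $\Theta$ on a function field $K/\mathbb C$ is *logarithmic* if it has at most simple poles on every smooth model. Its *skeleton* $\mathrm{Sk}(K,\Theta)$ is the closed cone, in the space of real valuations of $K/\mathbb C$, generated by the divisorial valuations along which $\Theta$ has a pole. We use these standard properties (see [dFKX, MMS]).

**(S1)** Let $\Delta$ be the polar divisor of $\Theta$ on a projective model $Y$. Suppose that $Y$ is smooth and $\operatorname{div}\Theta$ has simple normal crossing (snc) support, or that $(Y,\Delta)$ is dlt and $\operatorname{div}\Theta=-\Delta$. Then the skeleton consists of the monomial valuations at the generic points of the strata of $\Delta$, so it is the cone over $\mathcal D(\Delta)$. Its PL structure is defined by the functions $v\mapsto v(f)$, $f\in K^*$.

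**(S2)** For the invariant form of a torus, the skeleton is the vector space of monomial valuations. Translations act trivially on it.

**(S3)** For a finite Galois extension $L/K$, we have $\mathrm{Sk}(K,\Theta)=\mathrm{Sk}(L,\Theta)/\mathrm{Gal}(L/K)$.

Property (S3) holds because a finite extension multiplies $1+\operatorname{ord}_E\Theta$ by the ramification index. For the same reason, being logarithmic can be checked on a finite extension.

The next lemma uses the relation between $\omega$ and $K_2$, as in [FG].

**Lemma 2.1.** *The form $\Omega$ is logarithmic.*

*Proof.* Over a finite extension $F$ of $\mathbb C(X)$, the generic point gives a homomorphism $\pi\to SL_N(F)$. Goldman's cup product formula says that, up to a constant, $\omega$ is the value on the fundamental class of the group cocycle
$$(x,y)\longmapsto \operatorname{tr}(x^{-1}dx\wedge dy\,y^{-1})\in\Omega^2_{F/\mathbb C}.$$
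This cocycle is defined on $SL_\infty(F)$. The group $H_2(SL_\infty(F),\mathbb Z)=K_2(F)$ is generated by Steinberg symbols [Mi, §§5, 9]. These are the cycles $[x|y]-[y|x]$ with $x=\operatorname{diag}(f,f^{-1},1)$ and $y=\operatorname{diag}(f',1,f'^{-1})$. On such a cycle the cocycle equals $2\,d\log f\wedge d\log f'$. So $\omega$ and $\Omega$ are constant linear combinations of wedge products of forms $d\log f$. ∎

We write $\mathrm{Sk}(X)=\mathrm{Sk}(\mathbb C(X),\Omega)$.

## 3. Cutting along a curve

In this section $G$ is semisimple and simply connected, of rank $r$, and $R=R_\zeta(G)$. Fix opposite Borel subgroups $B^\pm=TU^\pm$, with Weyl group $W$. Put $k=g-1\geq1$. For $y=(a_1,\dots,b_k)\in G^{2k}$ write $c(y)=\prod_{i\le k}[a_i,b_i]$.

**Lemma 3.1.** *There is an open subset $P\subset G^{2k}$, isomorphic to a torus, with $c(P)\subset U^+TU^-$. It is stable under conjugation by $T$, and $T/Z(G)$ acts freely on it.*

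*Proof.* Fix a reduced word $(i_1,\dots,i_l)$ for the longest element $w_0\in W$. The products $x_{i_1}(z_1)\cdots x_{i_l}(z_l)$ of simple root elements, with all $z_j\ne0$, form an open torus $U^\circ\subset U^+$ contained in $B^-w_0B^-$ [FZ]. The group $T/Z(G)$ acts freely on it by conjugation.

Let $c_0=1,c_1,\dots,c_{4k}=c$ be the initial subwords of $c$, and put $F_j=c_j(y)B^-\in G/B^-$. Define $P$ by the open conditions
$$F_j=n_jB^-\ \text{ with } n_j\in U^+,\qquad n_{j-1}^{-1}n_j\in U^\circ .$$
It remains only to show that $P$ is a torus.

For $j\equiv1,2\pmod4$ put $\gamma_j=c_{j+1}c_j^{-1}=c_{j+2}c_{j-1}^{-1}$. Then
$$\gamma_j(F_{j-1},F_j)=(F_{j+2},F_{j+1}).\tag{1}$$
The two words $\gamma_j$ belonging to the $i$-th commutator are the conjugates of $b_i$ and $a_i^{-1}$ by $c_{4i-4}a_ib_i$. By induction on $i$, the $\gamma_j$ form a basis of the free group.

Conversely, choose $4k$ elements of $U^\circ$. They determine flags $F_0=B^-,F_1,\dots,F_{4k}$, and consecutive flags are opposite. The solutions $\gamma_j\in G$ of (1) form a $T$-torsor over $(U^\circ)^{4k}$, which is trivial because the base is a torus. A choice of all the $\gamma_j$ determines $y$. Equations (1) then read
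$$c_{j-1}^{-1}F_{j-1}=c_{j+2}^{-1}F_{j+2},\qquad c_j^{-1}F_j=c_{j+1}^{-1}F_{j+1}.$$
They force $F_j=c_j(y)F_0$ for all $j$. Hence $P\cong(U^\circ)^{4k}\times T^{2k}$. ∎

Let $\tilde R=\{(\rho,t)\in R\times T^{reg}: a_g\text{ is conjugate to }t\}$. It is an étale $W$-torsor over an open subset of $R$.

**Lemma 3.2.** *The variety $\tilde R$ is irreducible.*

*Proof.* Choose a regular unipotent $a_g\in U^-$, and $b_g$ with $b_ga_gb_g^{-1}\in U^+$. By (F3) they extend to a point $\rho_0\in R$. Write the equation of $R$ as $c(y)a_g=\zeta b_ga_gb_g^{-1}$.

A vector orthogonal to the right-translated derivatives of this equation in $y$ and $b_g$ is fixed by the entries of $y$ and by $b_ga_gb_g^{-1}$ (cf. [Go]). It is therefore also fixed by $a_g$, and so lies in $\mathfrak u^+\cap\mathfrak u^-=0$. Thus $a_g:R\to G$ is a submersion at $\rho_0$. By Steinberg's theorem, $G\to T/W$ is a submersion at regular elements.

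It follows that over a small neighbourhood of $\rho_0$, the cover $\tilde R$ is the product of a ball with the regular part of a ball around $1\in T$. This is connected. Since $R$ is irreducible and normal, $\tilde R$ is irreducible. ∎

### Coordinates

Let $V=\{y:c(y)\in\zeta U^+U^-\}$, and write $c(y)=\zeta u_+u_-^{-1}$ on $V$. For $(y,t,\tau)\in V\times T^{reg}\times T$ there are unique $m_\pm\in U^\pm$ with $m_\pm tm_\pm^{-1}=u_\pm t$. Put
$$a_g=m_-tm_-^{-1},\qquad b_g=m_+\tau m_-^{-1}.\tag{2}$$
Then $[a_g,b_g]=u_-u_+^{-1}$, so we obtain a point of $\tilde R$.

Conjugation by $m_-^{-1}$ turns $(a_g,b_g)$ into $(t,m_-^{-1}m_+\tau)$. So (2) identifies $G\times^T(V\times T^{reg}\times T)$ with an open subset of $\tilde R$: the set where $b_g$ lies in the big cell once $a_g$ has been conjugated to $t$. In particular $V$ is irreducible.

Let $\eta:P\to T$ be the middle factor of $c(y)\in U^+TU^-$. By (F3) and (F4), it is a translate of a surjective homomorphism. Its fibre $V_0=\eta^{-1}(\zeta)=V\cap P$ is nonempty and open in $V$. It is therefore irreducible, and so it is a torus. By (F4), $\mathbb V=V_0/T$ is a torus too. We conclude that
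$$L:=\mathbb C(\tilde R)^G=\mathbb C(\mathbb V\times T\times T)$$
is a Galois extension of $\mathbb C(X)$ with group $W$.

Write $\Omega_{\mathbb V}$, $dt$, $d\tau$ for the invariant volume forms of the three factors. Each is normalized as the wedge product of the $d\log$'s of a basis of characters.

**Proposition 3.3.** *We have $\Omega=c_\zeta\,\Omega_{\mathbb V}\wedge dt\wedge d\tau$ for a nonzero constant $c_\zeta$, and $|c_\zeta|$ does not depend on $\zeta$.*

*Proof.* We omit nonzero constants whose modulus is independent of $\zeta$. By Witten's formula ([Wi], [HP, Thm. 1]), $\Omega$ is the torsion of the cellular complex $\mathfrak g\to\mathfrak g^{2g}\to\mathfrak g$. The formula involves only the adjoint local system, so it holds for every $\zeta$.

The two arrows are the derivatives of the orbit map and of the relator. Thus, as in [HP, §3.1], $\Omega$ is the Haar form of $G^{2g}$, divided by the Haar form along the orbits and by the pullback of the Haar form under the relator.

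Conjugate $a_g$ to $t$ and write $b_g=m_-^{-1}m_+\tau$. By Weyl's formula, the Haar form of $G^{2g}$ divided by that of $G$ is
$$\det(1-\operatorname{Ad}t\,|\,\mathfrak g/\mathfrak t)\;dy\,dm_-\,dm_+\,dt\,d\tau,$$
divided by the Haar form of the residual conjugation by $T$. Conjugating by $m_-$ brings us to the form (2) and preserves the Haar form $dy$.

The substitution $u_\pm=m_\pm tm_\pm^{-1}t^{-1}$ is triangular for the height filtration, with Jacobian $\det(1-\operatorname{Ad}t\,|\,\mathfrak u^\pm)$. The Weyl determinant therefore cancels, leaving $dy\,du_-\,du_+\,dt\,d\tau$.

For $y\in P$ write $c(y)=v_+\eta(y)v_-^{-1}$. The relator $c(y)u_-u_+^{-1}$ is conjugate to $(u_+^{-1}v_+)\,\eta(y)\,(v_-^{-1}u_-)$. Dividing by its Haar form at the value $\zeta$ leaves
$$(dy/\eta^*dt)|_{V_0}\wedge dt\wedge d\tau .$$
On the torus $P$, the nowhere vanishing form $dy$ is a character times an invariant form. So $\Omega$ is a character times an invariant form on $\mathbb V\times T\times T$. A nonconstant character would give a pole of order at least two along a toric divisor, contrary to Lemma 2.1. This proves the formula.

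The fibres $\eta^{-1}(\zeta)$ for different $\zeta$ are translates of one another by torsion points of $P$. Characters have modulus one at such points, so $|c_\zeta|$ is independent of $\zeta$. ∎

### The Weyl group action

The group $W$ acts on $\tilde R$ through $t$. Translation of $\tau$ by $\sigma\in T$ multiplies $b_g$ on the right by $x\sigma x^{-1}$, where $a_g=xtx^{-1}$. So $W$ normalizes these translations in the standard way.

Hence $W$ acts birationally on $\mathbb Y=\mathbb V\times T$, the torus with coordinates $(y,t)$, and
$$w(p,\tau)=(wp,\ e_w(p)\,w(\tau))\tag{3}$$
for rational maps $e_w:\mathbb Y\dashrightarrow T$. By Proposition 3.3, $W$ preserves $\Omega_{\mathbb Y}=\Omega_{\mathbb V}\wedge dt$ up to sign.

**Lemma 3.4.** *Let $s$ be the reflection in a simple root $\alpha$. Then $s$ is defined at the generic point of the divisor $\mathbb V\times(\ker\alpha)^\circ\subset\mathbb Y$, and it restricts to the identity on this divisor.*

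*Proof.* By (2), $s(y,t)=(nyn^{-1},s(t))$, where $n\in G$ carries the pair of flags $(m_-\dot sB^-,m_+\dot sB^+)$ to $(B^-,B^+)$. We have
$$m_+\dot sB^+=x_\alpha(z)\dot sB^+,\qquad z=\frac{u_{+,\alpha}}{1-\alpha(t)},$$
where $u_{+,\alpha}$ is the $\alpha$-coordinate of $u_+$. This flag moves in a projective line whose point $z=\infty$ is $B^+$. Wherever $u_{+,\alpha}\neq0$, it therefore extends regularly across $\alpha(t)=1$, with value $B^+$. The same holds for the other flag.

By (F3), the coordinates $u_{\pm,\pm\alpha}$ are not identically zero on the irreducible variety $V$. So near a general point of the divisor we can choose $n$ regular, and equal to $1$ on the divisor. ∎

## 4. The skeleton

We return to general $G$. Let $T$, $W$ and $r$ refer to $G_{sc}$, and put $\mathfrak a=X_*(T)\otimes\mathbb R$.

**Theorem 4.1.** *There is an isomorphism of PL cones*
$$\mathrm{Sk}(X)\cong\mathbb R^{d-2r}\times(\mathfrak a\oplus\mathfrak a)/W .$$
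*The link of $\mathrm{Sk}(X)$ is a PL sphere of dimension $d-1$.*

*Proof.* In Steps 1–3 we assume $G=G_{sc}$. By (S2), $\mathrm{Sk}(\mathbb Y)=\mathbb R^{d-2r}\times\mathfrak a$. The group $W$ acts on it by homogeneous PL maps, and the projection to $\mathfrak a$ is equivariant.

*Step 1: a simple reflection $s=s_\alpha$ fixes the wall $\mathbb R^{d-2r}\times\ker\alpha$ pointwise.*

Choose torus coordinates $u,y_1,\dots,y_m$ on $\mathbb Y$, where $u$ is a character of $T$ with kernel $(\ker\alpha)^\circ$. Then $s^*u=u^{-1}$. So $s$ preserves, up to sign, the logarithmic form
$$\frac{u+1}{u-1}\,\Omega_{\mathbb Y}=\pm\, d\log\frac{(u-1)^2}{u}\wedge\bigwedge_j d\log y_j .$$
By (S1) on $(\mathbb P^1)^{m+1}$, the skeleton of this form consists of three half-spaces, for $u=0,1,\infty$, glued along our wall. The involution $s$ preserves the open half-space $\mathcal H=\{v(u-1)>0\}$. The numbers $v(u-1)$ and $v(y_j)$ are coordinates on $\mathcal H$, and $s$ preserves the first one.

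By Lemma 3.4, $s^*y_j/y_j=1+(u-1)f_j$, with $f_j$ regular at the generic point of $\{u=1\}$. If all $|v(y_j)|<1$ and $v(u-1)$ is large, this function has valuation zero. So $s$ fixes a nonempty open subset of $\mathcal H$.

By Newman's theorem [Ne], a periodic homeomorphism of a connected manifold that fixes a nonempty open set is the identity. Hence $s$ fixes $\mathcal H$, and by continuity it fixes the wall.

*Step 2: linearization on $\mathrm{Sk}(\mathbb Y)$.*

The stabilizer of a point $\lambda$ of the closed dominant chamber is generated by simple reflections. By Step 1, the rule
$$(b,w\lambda)\longmapsto w\cdot(b,\lambda)\qquad(\lambda\text{ dominant})$$
is well defined. It is an equivariant PL isomorphism onto $\mathrm{Sk}(\mathbb Y)$ from $\mathbb R^{d-2r}\times\mathfrak a$, where $W$ acts only on $\mathfrak a$.

*Step 3: linearization on $\mathrm{Sk}(L)$.*

By Proposition 3.3, $\mathrm{Sk}(L,\Omega)=\mathrm{Sk}(\mathbb Y)\times\mathfrak a$. Let $\beta$ be the second projection, and put
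$$\beta'(v)=\frac1{|W|}\sum_w w^{-1}\beta(wv).$$
This map is equivariant. By (3), $\beta'-\beta$ is a homogeneous PL function on $\mathrm{Sk}(\mathbb Y)$, so $\beta'$ can replace $\beta$ as a coordinate. Thus $\mathrm{Sk}(L,\Omega)\cong\mathbb R^{d-2r}\times\mathfrak a\times\mathfrak a$ with the diagonal action. Now apply (S3).

*Step 4: general $G$.*

For $\hat X$ we multiply the chart by the torus $Z^{2g}$. It remains to show that $\Gamma^{2g}=H^1(\Sigma,\Gamma)$ acts trivially on $\mathrm{Sk}(\hat X)$.

Multiplying $b_g$ by an element of $\Gamma$ is a translation of the chart, so it acts trivially by (S2). Mapping classes act on $\hat X$ and preserve $\Omega$. The conjugates of these translations by mapping classes generate $\Gamma^{2g}$. Hence $\mathrm{Sk}(X)=\mathrm{Sk}(\hat X)$.

Finally, the action of $W$ on $\mathfrak a\oplus\mathfrak a$ is generated by elements whose fixed space has codimension two. By Lange's theorem [La], the quotient of a Euclidean space by such a finite orthogonal group is a PL manifold without boundary. So the link is a PL sphere. (Topologically, this is Chevalley's isomorphism $\mathfrak t/W\cong\mathbb C^r$.) ∎

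**Lemma 4.2.** *If $f\in\mathcal O(X)$ satisfies $v(f)\ge0$ for all $v\in\mathrm{Sk}(X)$, then $f$ is constant.*

*Proof.* On the chart $Z^{2g}\times\mathbb V\times T^{reg}\times T$, the function $f$ is a Laurent polynomial in the variables other than $t$, with coefficients rational in $t$. It is nonnegative on all monomial valuations, so it depends only on $t$. Thus generically $f=f_1(a_g)$, with $a_g\in G_{sc}$.

The Dehn twist $(a_g,b_g)\mapsto(a_gb_g,b_g)$ preserves $\Omega$, so also $f=f_2(a_gb_g)$. By (F3), the pair $(a_g,b_g)$ ranges over all of $G_{sc}^2$. Hence $f$ is constant. ∎

## 5. Compactifications

We use the following results of [BCHM], over any projective base. For a $\mathbb Q$-factorial klt pair with big boundary and pseudoeffective log canonical class, the minimal model program (MMP) with scaling ends with a semiample log canonical class. Ample models exist, and only finitely many occur under small perturbations of the boundary in a fixed finite-dimensional space of divisors.

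**Proposition 5.1.** *(a) Every projective compactification $X_0$ of $X$ is dominated by a dlt compactification.*

*(b) There is a dlt compactification with $\operatorname{div}\Omega=-D$.*

*In both cases the components of $D$ can be taken $\mathbb Q$-Cartier.*

*Proof.* In case (b), start with any $X_0$. Since $X$ is affine, after blowing up at infinity and normalizing we may assume that $X_0\setminus X$ supports an ample effective divisor [Gd].

Take a log resolution $Y\to X_0$ carrying a relatively anti-ample effective exceptional divisor. Let $\Delta$ be the reduced preimage of the boundary. There is then an ample $\mathbb Q$-divisor $H-E'$, where $H\geq0$ has support $\Delta$, and $E'\ge0$ is exceptional with no component in $\Delta$. By (F2) and Lemma 2.1,
$$K_Y+\Delta\sim E:=\operatorname{div}\Omega+\Delta\ge0,$$
and each component of $E$ is exceptional or lies in $\Delta$.

For small $\epsilon>0$ and a general effective $A\sim_{\mathbb Q}H-E'$, the divisor $\Delta'=\Delta-\epsilon(H-E')+\epsilon A$ is a big klt boundary with $\Delta'\sim_{\mathbb Q}\Delta$. Run the $(K_Y+\Delta)$-MMP, over $X_0$ in case (a) and over a point in case (b). We obtain a dlt pair $(Y_1,\Delta_1)$ and a fibration $Y_1\to Y_2$ such that $K_{Y_1}+\Delta_1$ is pulled back from $Y_2$. Subscripts $1$ denote pushforwards to $Y_1$.

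Over $Y_2$, a small multiple $\epsilon'H_1$ is equivalent to the big klt class $K_{Y_1}+\Delta_1'+\epsilon'H_1$. Let $\bar X$ be its ample model over $Y_2$, and let $D$ be the pushforward of $\Delta$. By finiteness of models, we can perturb the coefficients of $H$ so that all nearby divisors supported on $\Delta$ have the same ample model. Then every component of $D$ is $\mathbb Q$-Cartier.

The pair $(\bar X,D)$ is crepant to $(Y_1,\Delta_1)$. Consider a divisor over it with log discrepancy zero. The MMP strictly increases discrepancies over the locus it modifies. So the centre of this divisor on $Y$ is a stratum of $\Delta$, and $Y\dashrightarrow Y_1$ is an isomorphism at its generic point.

That point is not in $E'$. Hence the sections of a multiple of $H-E'$, viewed as sections of the same multiple of $H_1$, embed a neighbourhood of it. So $Y_1\dashrightarrow\bar X$ is an isomorphism there too. This proves that $(\bar X,D)$ is dlt.

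In case (a), $Y_2\to X_0$ is an isomorphism over $X$ because $X$ is canonical. The same holds for $\bar X\to Y_2$, because $H_1$ vanishes over $X$.

In case (b), a function with poles only on $E$ is regular on $X$, and it is nonnegative on $\mathrm{Sk}(X)$ by (S1). By Lemma 4.2 it is constant. So $Y_2$ is a point and $E_1=0$, which gives $\operatorname{div}\Omega=-D$. The MMP contracts only components of $E$. Therefore
$$\bar X\setminus D=\operatorname{Spec}\mathcal O(Y_1\setminus\Delta_1)=X.\qquad∎$$

**Proof of Theorem A.** Existence is Proposition 5.1(b). If $K_{\bar X}+D\sim_{\mathbb Q}0$, the effective divisor $\operatorname{div}\Omega+D$ is zero. Apply (S1) and Theorem 4.1. ∎

By [dFKX, Thm. 3], the dual complex of a dlt pair is homotopy equivalent to that of the preimage of its boundary on a log resolution. Passing to a common resolution shows that $\mathcal D(D)\simeq S^{d-1}$ for *every* dlt compactification of $X$.

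### The evaluation map

Choose neighbourhoods $U_i\supset D_i$ such that each inclusion $\bigcap_{i\in I}D_i\subset\bigcap_{i\in I}U_i$ is a bijection on connected components. For $x\in X\cap\bigcup U_i$, the component of $\bigcap_{U_i\ni x}U_i$ containing $x$ labels a closed cell $\sigma(x)$ of $\mathcal D(D)$.

A partition of unity subordinate to the sets $U_i\cap X$ gives the barycentric coordinates of a point $\mathrm{ev}(x)\in\sigma(x)$. Any two maps taking each $x$ into $\sigma(x)$ are linearly homotopic. So the homotopy class of $\mathrm{ev}$ near infinity is independent of the choices.

**Lemma 5.2** (cf. [HS, Lemma 2.1]). *Let $q:(\bar X',D')\to(\bar X,D)$ be a morphism of dlt compactifications of $X$. There is a homotopy equivalence $q_*:\mathcal D(D')\to\mathcal D(D)$ with $q_*\mathrm{ev}'\simeq\mathrm{ev}$.*

*Proof.* For each $j$ choose $i(j)$ with $q(D_j')\subset D_{i(j)}$. This defines a cellwise linear map $q_*$. If $U'_j\subset q^{-1}U_{i(j)}$, then $q_*\mathrm{ev}'(x)\in\sigma(x)$, which gives the homotopy.

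View a point of $\mathcal D(D)$ as a monomial valuation $v$. Its centre on $\bar X'$ lies in a smallest stratum of $D'$. Let $\iota(v)$ be the point of the corresponding cell with coordinates proportional to the values $v(\mathcal I_{D'_j})$. Values on ideal sheaves vary continuously with $v$, so $\iota$ is continuous.

The map $q_*\iota$ sends each closed cell into itself, so it is homotopic to the identity. Both complexes are homotopy $(d-1)$-spheres, so $q_*$ is an equivalence. ∎

By Proposition 5.1(a), the existence and the absolute degree of a map $\phi$ with $\phi\circ\mathrm{ev}\simeq\bar\chi$ can therefore be checked on any one dlt compactification.

## 6. Growth rates determine the limiting spectral curve

In this section the group is $SL_n$, with Hitchin base $\mathcal A_n$. Write $\log^+=\max(\log,0)$.

**Theorem 6.1.** *There is a countable set $\mathcal F_n$ of invariant regular functions on $\operatorname{Hom}(\pi,SL_n)$ with the following property. Let $\rho_i,\rho_i'$ be semisimple representations and let $t_i,t_i'\to\infty$. Suppose that $t_i^{-1}\cdot\chi(\rho_i)\to a$, that $t_i'^{-1}\cdot\chi(\rho'_i)\to a'$, and that*
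$$t_i^{-1}\log^+|p(\rho_i)|-t_i'^{-1}\log^+|p(\rho_i')|\to0\qquad\text{for all }p\in\mathcal F_n .$$
*Then $a=a'$.*

### Notation

Let $\mathcal P$ be the space of Hermitian norms of determinant one on $\mathbb C^n$. Let $\kappa(p,q)\in\mathbb R^n$ be the decreasing list of logarithms of the singular values of $\mathrm{id}:(\mathbb C^n,p)\to(\mathbb C^n,q)$. Then $|\kappa(p,q)|$ is the nonpositively curved symmetric metric on $\mathcal P$.

A superscript $[k]$ denotes the sum of the first $k$ entries of a vector. So $\kappa^{[k]}$ is the logarithm of an operator norm on $\Lambda^k\mathbb C^n$. We will use the majorization inequality: if $\kappa,\lambda$ are decreasing with sum zero, and $\kappa^{[k]}\le\lambda^{[k]}$ for all $k$, then $|\kappa|\le|\lambda|$.

Write $\Sigma=\mathbb H/\pi$, and let $\|\cdot\|$ be the $L^2$ norm on the unit tangent bundle of $\Sigma$. A semisimple $\rho$ has an equivariant harmonic map $f:\mathbb H\to\mathcal P$ [Co]. It minimizes $\|df\|$ among equivariant locally Lipschitz maps. The flat connection is $\nabla+\theta+\theta^*$, where $\nabla$ is unitary and $\theta$ is the Higgs field.

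For a tangent vector $\xi$, let $\mu(\xi)$ be the decreasing list of eigenvalues of $-\theta(\xi)-\theta(\xi)^*$. Differentiating norms of flat sections gives
$$|df(\xi)|=|\mu(\xi)|,\qquad \kappa^{[k]}(f(x),f(y))\le\int_{[x,y]}\mu^{[k]}.\tag{4}$$

For $a\in\mathcal A_n$, let $\lambda_a(\xi)$ be the decreasing list of the numbers $-2\operatorname{Re}z_j$, where the $z_j$ are the roots of the polynomial $a(\xi)$. It is continuous in $(a,\xi)$. The function $\lambda_a$ determines $a$, because the $k$-th Fourier coefficient of $\vartheta\mapsto\sum_j(2\operatorname{Re}e^{i\vartheta}z_j)^k$ is $\sum_j z_j^k$.

**Lemma 6.2.** *There are constants $C$ and, for each $\varepsilon>0$, $C_\varepsilon$, independent of $\rho$, such that*
$$\sup|\mu|\le C\|\mu\|,\qquad \|\mu-\lambda_{\chi(\rho)}\|\le\varepsilon\|\mu\|+C_\varepsilon .$$

*Proof.* The Eells–Sampson Bochner formula gives $\Delta|df|^2\ge c\,|[\theta,\theta^*]|^2-2|df|^2$ with $c>0$. The mean value inequality gives the first bound. Integration gives $\|[\theta,\theta^*]\|\le C\|\mu\|$.

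For a normal matrix $A$, the eigenvalues of $A+A^*$ are twice the real parts of those of $A$. By homogeneity and compactness of the unit sphere, for any matrix $A$ the two ordered lists differ by at most $\varepsilon|A|+C_\varepsilon|[A,A^*]|^{1/2}$. Therefore
$$\|\mu-\lambda_{\chi(\rho)}\|\le C\varepsilon\|\mu\|+C'_\varepsilon\|\mu\|^{1/2}.$$
This implies the second bound. ∎

### Proof of Theorem 6.1

Let $f_i$ and $\mu_i$ belong to $\rho_i$. By Lemma 6.2, $f_i$ is $O(t_i)$-Lipschitz, and $\mu_i/t_i\to\lambda_a$ in $L^2$. Put $\bar\lambda=\frac12(\lambda_a+\lambda_{a'})$. We will construct competitors for $f_i$ and deduce that
$$\|\lambda_a\|\le\|\bar\lambda\|.\tag{5}$$
By symmetry we then have $\|\lambda_{a'}\|\le\|\bar\lambda\|$ as well. The parallelogram law gives $\lambda_a=\lambda_{a'}$, and so $a=a'$.

*Step 1: bounds on segments.* For all $x,y\in\mathbb H$,
$$\limsup_i t_i^{-1}\kappa^{[k]}(f_i(x),f_i(y))\le\int_{[x,y]}\lambda_a^{[k]}.\tag{6}$$
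To see this, average (4) over the segments of length $d(x,y)$ whose initial vector lies in a small neighbourhood of that of $[x,y]$. The geodesic flow preserves Liouville measure, so $L^2$ convergence lets us pass to the limit. Then shrink the neighbourhood, using the Lipschitz bound and the continuity of $\lambda_a$.

*Step 2: the functions.* For each $m\ge1$ fix a $\pi$-invariant $1/m$-dense set $\Lambda_m\subset\mathbb H$ with finitely many orbits, represented by $x_1,\dots,x_l$. An *edge* is a $\pi$-orbit of ordered pairs of points of $\Lambda_m$ at distance at most $3$. There are finitely many edges. Represent each edge $e$ by a pair $(\gamma_ex_j,x_{j'})$.

Let $\mathcal G=SL_n^l$ act on
$$\mathbb W=\bigoplus_{e}\bigoplus_{k=1}^{n-1}\operatorname{End}(\Lambda^k\mathbb C^n)$$
by $A_{e,k}\mapsto\Lambda^kg_{j'}\,A_{e,k}\,\Lambda^kg_j^{-1}$. Put $A(\rho)=(\Lambda^k\rho(\gamma_e))_{e,k}$.

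Every $\rho$-equivariant map $u:\Lambda_m\to\mathcal P$ has the form $u(x_j)=|g_j(\cdot)|$ for some $\mathbf g\in\mathcal G$, and conversely. Writing $u(e)$ for the image of the pair $e$, we have
$$\kappa^{[k]}(u(e))=\log\|(\mathbf g\cdot A(\rho))_{e,k}\|_{op}.\tag{7}$$

Choose finitely many nonconstant generators $Q$ of $\mathbb C[\mathbb W]^{\mathcal G}$, each homogeneous in every summand. Let $\mathcal F_n$ consist of the functions $Q(A(\rho))$, for all $m$ and all these $Q$.

We need one fact from invariant theory: *there is a bounded subset of $\mathbb W$ that meets every orbit on which all $|Q|\le1$.* Indeed, every orbit closure contains a vector of minimal norm. These vectors form a closed cone that meets the null cone only at $0$ [KN]. By homogeneity, those with all $|Q|\le1$ form a bounded set, and a bounded open neighbourhood of it has the required property.

*Step 3: discrete competitors.* Fix $m$, and let $Q$ have multidegree $(d_{e,k})$. By invariance of $Q$, (6), (7) and $\lambda_a^{[k]}\ge0$,
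$$\limsup_i t_i^{-1}\log^+|Q(A(\rho_i))|\le\sum d_{e,k}\int_e\lambda_a^{[k]} .$$
The analogous bound holds for the primed data. By hypothesis the two left sides are equal. So the displayed bound also holds with $\bar\lambda$ in place of $\lambda_a$.

Multiply the $(e,k)$ component of $A(\rho_i)$ by $\exp\big(-t_i(\int_e\bar\lambda^{[k]}+\varepsilon_i)\big)$. For a suitable sequence $\varepsilon_i\to0$, all $|Q|\le1$ on the resulting vectors. By Step 2 there are $\rho_i$-equivariant maps $u_i:\Lambda_m\to\mathcal P$ with
$$t_i^{-1}\kappa^{[k]}(u_i(e))\le\int_e\bar\lambda^{[k]}+o(1)\qquad\text{for all }e,k.$$
By majorization,
$$t_i^{-1}|\kappa(u_i(e))|\le\int_e|\bar\lambda|+o(1).\tag{8}$$

*Step 4: smoothing.* The function $\ell(z,z')=\int_{[z,z']}|\bar\lambda|$ is continuous and $\pi$-invariant. Fix $0<\delta<1/4$. Extend $u_i$ to $\mathbb H$, measurably and equivariantly, by taking its value at a nearest point of $\Lambda_m$. If $m$ is large, and then $i$ is large, (8) gives
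$$d(u_i(z),u_i(z'))\le t_i\,(\ell(z,z')+\delta^2)\qquad\text{whenever }d(z,z')\le1.\tag{9}$$

Let $\bar u_i(x)$ be the barycentre of $u_i$ over the disc $B(x,\delta)$. In $\mathcal P$, the distance between two barycentres is at most the mean distance under any coupling of the two measures [St, Thm. 6.3]. Couple $B(x,\delta)$ with $B(x',\delta)$ by the identity on their intersection, and elsewhere by reflection in the bisector of $x$ and $x'$. This shows that the equivariant map $\bar u_i$ is locally Lipschitz.

Now let $x'=\exp_x(\epsilon\xi)$ with $|\xi|=1$, and put $z_\vartheta=\exp_x(\delta e^{i\vartheta}\xi)$. For $|\vartheta|<\pi/2$, the crescent $B(x',\delta)\setminus B(x,\delta)$ has width $\epsilon\cos\vartheta+o(\epsilon)$ at $z_\vartheta$. Letting $\epsilon\to0$ and using (9), we get almost everywhere
$$t_i^{-1}|d\bar u_i(\xi)|\le\frac{\sinh\delta}{\operatorname{area}B(x,\delta)}\int_{-\pi/2}^{\pi/2}\big(\ell(z_{\pi-\vartheta},z_\vartheta)+\delta^2\big)\cos\vartheta\,d\vartheta .$$
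As $\delta\to0$ we have $\ell(z_{\pi-\vartheta},z_\vartheta)=2\delta\cos\vartheta\,|\bar\lambda(\xi)|+o(\delta)$ uniformly. So the right side tends uniformly to $|\bar\lambda(\xi)|$.

Since $f_i$ minimizes energy, $\|\mu_i\|\le\|d\bar u_i\|$. Divide by $t_i$, let $i\to\infty$, and then let $\delta\to0$. This proves (5). ∎

## 7. The Hitchin map factors through the dual complex

**Proposition 7.1.** *There is a continuous map $\phi:\mathcal D(D)\to S(\mathcal A)$ with $\phi\circ\mathrm{ev}\simeq\bar\chi$ near infinity.*

*Proof.* Choose finitely many representations $G'\to SL_{n_j}$ whose characteristic polynomials separate the points of $\mathfrak g/\!\!/G$. For $G_{ad}$ this is possible because traces of powers span the invariant polynomials. For each coordinate $z$ of the torus factor, use $z\oplus z\oplus z^{-2}$.

The induced map $\mathcal A\to\prod\mathcal A_{n_j}$ is injective and commutes with scaling. So Theorem 6.1 holds for $X$, with a countable set $\mathcal F\subset\mathcal O(X)$. Enlarge $\mathcal F$ to contain a finite set $F_0$ of generators of $\mathcal O(X)$, and put $h=\max_{p\in F_0}\log^+|p|$. Let $|\cdot|$ be a continuous function on $\mathcal A$, positive away from $0$ and homogeneous of degree one under scaling.

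*The functions $h$ and $|\chi|$ are comparable near infinity.* The map from $X$ to the product of the $SL_{n_j}$-character varieties is proper, because $\chi$ is. It is therefore finite, and elements of $F_0$ are bounded by polynomials in finitely many traces. Lemma 6.2 and (4) then give $h\le C(1+|\chi|)$.

Conversely, suppose $x_i\to\infty$ and $h(x_i)=o(|\chi(x_i)|)$. Put $t_i=|\chi(x_i)|$, and pass to a subsequence with $t_i^{-1}\cdot\chi(x_i)\to a$. Comparing with a constant sequence in Theorem 6.1 gives $a=0$. But $|a|=1$, a contradiction.

*Finitely many functions suffice.* Identify $S(\mathcal A)$ with the unit sphere of $\mathbb R^d$, and put $\ell_p=\log^+|p|/h$. There are $\varepsilon>0$ and a finite set $F$, with $F_0\subset F\subset\mathcal F$, such that
$$h(x),h(x')>\varepsilon^{-1}\ \text{ and }\ \max_{p\in F}|\ell_p(x)-\ell_p(x')|<\varepsilon\quad\Longrightarrow\quad|\bar\chi(x)-\bar\chi(x')|<\tfrac12 .\tag{10}$$
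Otherwise, exhaust $\mathcal F$ and let $\varepsilon\to0$ to obtain two sequences $x_i,x_i'$. With $t_i=h(x_i)$ and $t_i'=h(x_i')$, their rescaled Hitchin images subconverge to nonzero limits with different directions. This contradicts Theorem 6.1.

*Construction of $\phi$.* By Proposition 5.1(a) and Lemma 5.2, we may assume that every $p\in F$ extends to a morphism $\bar X\to\mathbb P^1$, and that the $D_j$ are $\mathbb Q$-Cartier. Choose metrics on the $\mathbb Q$-line bundles $\mathcal O(D_j)$, with canonical sections $s_j$, and put
$$\delta_j=\max(0,-\log\|s_j\|-c).$$
For large $c$, the functions $\delta_j/\sum_i\delta_i$ define $\mathrm{ev}$.

If $p$ has polar divisor $\sum m_j(p)D_j$, then $\log^+|p|=\sum m_j(p)\delta_j+O(1)$. Hence $\ell_p=g_p\circ\mathrm{ev}+o(1)$ at infinity, where
$$g_p(w)=\frac{\sum_j m_j(p)w_j}{\max_{q\in F_0}\sum_j m_j(q)w_j}.$$
The denominator is positive, because along each $D_j$ some element of $F_0$ has a pole.

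By (10), there are a neighbourhood $N$ of infinity and a finite open cover $\{O\}$ of $\mathcal D(D)$ such that $\bar\chi$ varies by less than $\frac12$ on each $N\cap\mathrm{ev}^{-1}(O)$. The set $\mathrm{ev}(N)$ is dense, since $D$ is snc at the generic point of every stratum. Choose points $x_O\in N\cap\mathrm{ev}^{-1}(O)$ and a subordinate partition of unity $\psi_O$. Put $\Phi=\sum_O\psi_O\,\bar\chi(x_O)$.

Then $|\Phi\circ\mathrm{ev}-\bar\chi|<\frac12$ on $N$, and by density $|\Phi|\ge\frac12$ everywhere. Take $\phi=\Phi/|\Phi|$. The normalized straight-line homotopy joins $\phi\circ\mathrm{ev}$ to $\bar\chi$. ∎

## 8. The degree: proof of Theorem B

Since $\mathcal D(D)\simeq S^{d-1}$, it remains to prove that $|\deg\phi|=1$. We work on the compactification of Proposition 5.1(b).

### The component containing the Hitchin section

One component of the ordinary character variety contains a continuous section of $\chi$ [Hi]. Restricting it to a large sphere gives a map $\sigma:S(\mathcal A)\to X$, with image near infinity, such that $\bar\chi\sigma=\mathrm{id}$. Thus $\phi\circ(\mathrm{ev}\circ\sigma)\simeq\mathrm{id}$, and $|\deg\phi|=1$.

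This proves Theorem B for that component. In particular it settles the ordinary character varieties of $GL_n$, $SL_n$ and all simply connected groups, since these are connected.

### The other components and twists

Fix $G$. We show that $|\deg\phi|$ is independent of $\zeta$ and of the component $X$.

By (F2), $\Omega$ extends to a closed holomorphic form on a resolution $\tilde X$ of $X$. For a proper map $u:X\to\mathbb R^d$, put
$$\operatorname{per}(u)=\Big|\int_{\tilde X}u^*[\mathrm{pt}]\cup[\Omega]\Big|,\qquad[\mathrm{pt}]\in H^d_c(\mathbb R^d,\mathbb Z).$$
The class $u^*[\mathrm{pt}]$ is the coboundary of the pullback of the generator of $H^{d-1}(S^{d-1})$ by the radial part of $u$. We apply this to $\chi$ and to
$$\boldsymbol\delta=(\delta_j):X\to\operatorname{Cone}\mathcal D(D)\cong\mathbb R^d,$$
whose radial part is $\mathrm{ev}$. Proposition 7.1 gives
$$\operatorname{per}(\chi)=|\deg\phi|\cdot\operatorname{per}(\boldsymbol\delta).\tag{11}$$

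**The period of $\boldsymbol\delta$.** Take local equations $z_1,\dots,z_d$ for $D$ at a zero-dimensional stratum, and choose the metrics to be standard there. Over a point deep in the corresponding cone, the fibre of $\boldsymbol\delta$ is a torus $\{|z_j|=\epsilon_j\}$. So $\operatorname{per}(\boldsymbol\delta)=(2\pi)^d|\mathrm{res}|$, where $\mathrm{res}$ is the value of $\Omega/\bigwedge d\log z_j$ at the stratum.

Choose a general valuation $v$ in this cone, with rationally independent weights. Its residue field is $\mathbb C$. Up to sign, $\mathrm{res}$ can be computed at $v$ using any functions whose values form a basis of the value group. A finite extension therefore multiplies $|\mathrm{res}|$ by the ramification index. In a Galois extension this index is the order of the stabilizer.

By the proof of Theorem 4.1, the stabilizer is all of $\Gamma^{2g}$ for $\hat X\to X$, and it is trivial for the $W$-cover of $\hat X$. By Proposition 3.3, $|\mathrm{res}|$ is thus $|c_{\hat\zeta}|/|\Gamma|^{2g}$ times a fixed constant coming from $Z^{2g}$. Hence $\operatorname{per}(\boldsymbol\delta)$ is nonzero and independent of $(\zeta,X)$.

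**The period of $\chi$.** It equals the period for $X'$ times the degree of $X\to X'$, and this degree is fixed by (F1). Since $G'$ is a product of a torus and simple adjoint groups, we may assume that $G$ is simple and adjoint.

Fix a general $a\in\mathcal A$, with smooth connected cameral cover $\Sigma_a\to\Sigma$. We use the abelianization theorem [Fa, DG, DP], in the following form.

* The Higgs bundles over $a$ are stable and have no nontrivial automorphisms.
* In every component $X$, the fibre $F=\chi^{-1}(a)$ is a torsor under the same abelian variety $J_a$.
* The pullbacks of these bundles to $\Sigma_a$ have canonical Borel reductions. For each root $\alpha$, the associated line bundle defines a map $F\to\operatorname{Pic}\Sigma_a$. This map is equivariant for a homomorphism $J_a\to\operatorname{Pic}^0\Sigma_a$ that does not depend on $X$.

Thus $F$ lies in the smooth locus of $X$, there is a universal bundle $\mathbb E$ on $\Sigma\times F$, and $\operatorname{per}(\chi)=|\int_F\Omega|$. By Chern–Weil theory [AtB, §9], $[\omega]|_F$ is a fixed multiple of
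$$\int_\Sigma \operatorname{ch}_2(\operatorname{ad}\mathbb E)=\frac1{2|W|}\sum_\alpha\int_{\Sigma_a}c_1(\mathbb L_\alpha)^2,\tag{12}$$
where the $\mathbb L_\alpha$ are the root line bundles on $\Sigma_a\times F$.

The class $c_1(\mathbb L_\alpha|_{x\times F})$ is independent of $x\in\Sigma_a$. For unramified $x$, replacing $x$ by $s_\alpha x$ exchanges the root spaces of $\alpha$ and $-\alpha$. So this class vanishes rationally.

Hence (12) depends only on the Künneth components of the $c_1(\mathbb L_\alpha)$ in $H^1(\Sigma_a)\otimes H^1(F)$. Under the identification $H^*(F)=H^*(J_a)$, these are determined by the homomorphisms $J_a\to\operatorname{Pic}^0\Sigma_a$. So $\operatorname{per}(\chi)$ is independent of $X$.

By (11), $|\deg\phi|$ is the same for all $(\zeta,X)$. It equals $1$ on the component containing the Hitchin section. This proves Theorem B. ∎

## References

[ArB] H. Argüz, P. Bousseau, *Log Calabi–Yau compactifications of SL(2,ℂ) character varieties*, arXiv:2608.10918.

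[AtB] M. Atiyah, R. Bott, *The Yang–Mills equations over Riemann surfaces*, Phil. Trans. R. Soc. A 308 (1983).

[BCHM] C. Birkar, P. Cascini, C. Hacon, J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. 23 (2010).

[Co] K. Corlette, *Flat G-bundles with canonical metrics*, J. Differential Geom. 28 (1988).

[DDW] G. Daskalopoulos, S. Dostoglou, R. Wentworth, *On the Morgan–Shalen compactification of the SL(2,ℂ) character varieties of surface groups*, arXiv:math/9810034.

[dFKX] T. de Fernex, J. Kollár, C. Xu, *The dual complex of singularities*, arXiv:1212.1675.

[DG] R. Donagi, D. Gaitsgory, *The gerbe of Higgs bundles*, Transform. Groups 7 (2002).

[DP] R. Donagi, T. Pantev, *Langlands duality for Hitchin systems*, Invent. Math. 189 (2012).

[Fa] G. Faltings, *Stable G-bundles and projective connections*, J. Algebraic Geom. 2 (1993).

[FG] V. Fock, A. Goncharov, *Moduli spaces of local systems and higher Teichmüller theory*, Publ. Math. IHÉS 103 (2006).

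[FZ] S. Fomin, A. Zelevinsky, *Double Bruhat cells and total positivity*, J. Amer. Math. Soc. 12 (1999).

[Gd] J. Goodman, *Affine open subsets of algebraic varieties and ample divisors*, Ann. of Math. 89 (1969).

[Go] W. Goldman, *The symplectic nature of fundamental groups of surfaces*, Adv. Math. 54 (1984).

[Hi] N. Hitchin, *Lie groups and Teichmüller space*, Topology 31 (1992).

[HP] M. Heusener, J. Porti, *Holomorphic volume forms on representation varieties of surfaces with boundary*, arXiv preprint (2018).

[HS] P. Huang, T. Su, *The geometric P=W conjecture for rank two character varieties*, arXiv:2612.03158.

[HSS] H.-C. Herbig, G. Schwarz, C. Seaton, *When does the zero fiber of the moment map have rational singularities?*, arXiv:2108.07306.

[KN] G. Kempf, L. Ness, *The length of vectors in representation spaces*, Lecture Notes in Math. 732 (1979).

[KNPS] L. Katzarkov, A. Noll, P. Pandit, C. Simpson, *Harmonic maps to buildings and singular perturbation theory*, arXiv:1311.7101.

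[La] C. Lange, *Characterization of finite groups generated by reflections and rotations*, J. Topol. 9 (2016).

[Li] J. Li, *The space of surface group representations*, Manuscripta Math. 78 (1993).

[Mi] J. Milnor, *Introduction to algebraic K-theory*, Princeton Univ. Press, 1971.

[MMS] M. Mauri, E. Mazzon, M. Stevenson, *On the geometric P=W conjecture*, arXiv:1810.11837.

[Ne] M. H. A. Newman, *A theorem on periodic transformations of spaces*, Quart. J. Math. 2 (1931).

[Re] R. Ree, *Commutators in semi-simple algebraic groups*, Proc. Amer. Math. Soc. 15 (1964).

[Sh] C. Shu, *Singularities of character varieties*, arXiv:2412.03436.

[Si1] C. Simpson, *Moduli of representations of the fundamental group of a smooth projective variety II*, Publ. Math. IHÉS 80 (1994).

[Si2] C. Simpson, *The dual boundary complex of the SL₂ character variety of a punctured sphere*, Ann. Fac. Sci. Toulouse Math. 25 (2016).

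[St] K.-T. Sturm, *Probability measures on metric spaces of nonpositive curvature*, Contemp. Math. 338 (2003).

[Su1] T. Su, *Cell decomposition and dual boundary complexes of character varieties*, arXiv:2307.16657.

[Su2] T. Su, *Log Calabi–Yau compactifications of relative character varieties*, arXiv:2611.39056.

[Wi] E. Witten, *On quantum gauge theories in two dimensions*, Comm. Math. Phys. 141 (1991).
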